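\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\def\BQ{\mathbb Q}
\def\BC{\mathbb C}
\def\BZ{\mathbb Z}
\def\BE{\mathbb E}
\def\calB{\mathcal B}
\def\calF{\mathcal F}
\def\calS{\mathcal S}
\def\calW{\mathcal W}
\def\calZ{\mathcal Z}
\def\Tr{\operatorname{Tr}}
\def\rev{\mathrm{rev}}
\def\code{\mathsf c}

\begin{document}

\title[Non-solvability of the planar limit]{Non-solvability of the planar limit of a multi-matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The planar limit of a polynomial matrix model is analytic near the origin. For one matrix it also satisfies a linear differential equation, and so continues far beyond its disc of convergence. We show that these further properties fail as soon as there are two matrices.

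For almost every two-matrix potential of sufficiently high degree, the planar limit satisfies no algebraic differential equation in the coupling constant. This proves, in a precise form, the common belief that generic multi-matrix models are not exactly solvable. We also give an explicit two-matrix model whose planar limit has its circle of convergence as a natural boundary. Finally, we determine which numbers are radii of convergence of planar limits with rational couplings. They are exactly the positive lower limits of computable sequences of rationals. In particular the radius can be uncomputable. We also show that the existence of an analytic continuation is undecidable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Formal multi-matrix models and their planar limit}

Let $X_1,\dots,X_r$ be independent Hermitian matrices of size $N$, each with density proportional to $\exp(-N\Tr X^2/2)$. A \emph{potential} is a noncommutative polynomial $W=\sum_w a_wX_w$, where $w$ runs over words in $r$ letters. The Gaussian term is not included in $W$. As a formal series in the $a_w$,
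\[
\log\BE\exp(N\Tr W)=\sum_{g\ge0}N^{2-2g}\calF_g(W).
\]
The term $\calF_0$ is the \emph{planar limit}. By Wick's theorem \cite{BIPZ,GM},
\begin{equation}\label{eq.wick}
\calF_0(W)=\sum_{n\ge1}\frac1{n!}\,\kappa_n(W,\dots,W),
\end{equation}
where $\kappa_n$ is the following multilinear form. Write words $w_1,\dots,w_n$ counterclockwise on the sides of $n$ polygons. Then $\kappa_n(w_1,\dots,w_n)$ counts the pairings of sides with equal letters that glue the polygons into an oriented sphere. The empty word counts as a sphere by itself.

A \emph{family} is a potential $W_t$ whose coefficients are polynomials in $t$ that vanish at $t=0$. Its planar limit is the power series $F(t)=\calF_0(W_t)$.

Planar maps are only exponentially numerous, so $F$ has a positive radius of convergence \cite{KNN,tH}. This is the property which 't Hooft conjectured for planar gauge theory. Garoufalidis and Popescu \cite{GP} proved a sharp form of it for one matrix. For several matrices, Guionnet and Maurel-Segala \cite{GM} showed that the sum of the series, at small self-adjoint potentials, is the true large $N$ limit of the matrix integral with a norm cutoff.

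\subsection{Holonomicity and solvability}

Convergence matters because one hopes to compute the sum and follow it to strong coupling. For one matrix this can be done. In the gradings of \cite[\S1.5]{GP}, the planar limit of a polynomial potential is \emph{holonomic}: it solves a linear differential equation with polynomial coefficients. It therefore continues along every path that avoids a finite set. For rational couplings its radius of convergence, if finite, is an algebraic number.

Some models with several matrices have been solved as well. A power series $f$ is \emph{differentially algebraic} if $P(t,f,f',\dots,f^{(k)})=0$ for a nonzero complex polynomial $P$. Otherwise it is \emph{hypertranscendental}. Differentially algebraic functions include holonomic, elliptic, modular and Painlev\'e functions. The class is closed under field operations, integration, composition and inversion, so it is a generous reading of the word ``solvable''. It contains the planar limits of the Ising model \cite{Ka,BS} and the Potts model \cite{BBM}. It also contains that of the ice model \cite{Ko}, which is not holonomic \cite{BE}.

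General multi-matrix models are widely regarded as unsolvable, and they are now studied numerically; see \cite{Li,KZ,KP}. To our knowledge, however, no polynomial matrix model has been shown to have a hypertranscendental planar limit, or a planar limit that cannot be continued. We prove that the first behavior is the generic one and that the second occurs.

\subsection{Generic planar limits are hypertranscendental}

A \emph{grading} $\delta$ associates to a potential $W$ the series
\[
F_W(t)=\calF_0\Big(\sum_w a_w\,t^{\delta(w)}X_w\Big).
\]
We use the \emph{coupling grading} $\delta(w)=1$, for which $F_W(t)=\calF_0(tW)$. We also use the two gradings of \cite{GP}: the \emph{edge grading} $\delta(w)=|w|/2$ and the \emph{face grading} $\delta(w)=|w|/2-1$. In the face grading only words of length at least $3$ are allowed. In all cases $F_W$ is a power series in $t$ whose coefficients are rational polynomials in the $a_w$. We call $W$ \emph{symmetric} if $a_w$ is unchanged when $w$ is reversed.

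\begin{theorem}\label{thm.generic}
There are constants $d_0$ and $r_0$ with the following property. Let $\calW$ be one of the following complex vector spaces, with the indicated grading.
\begin{itemize}
\item[(a)] All potentials, or all symmetric potentials, of degree at most $d$ in $r$ matrices, where $d\ge d_0$ and $r\ge2$, with the coupling grading.
\item[(b)] The same spaces for $r\ge3$, with the edge grading or the face grading.
\item[(c)] All homogeneous cubic potentials in $r\ge r_0$ matrices, with the coupling grading.
\end{itemize}
Then the set of $W\in\calW$ for which $F_W$ is differentially algebraic is a countable union of proper algebraic subsets of $\calW$, each defined over $\BQ$.
\end{theorem}

Thus $F_W$ is hypertranscendental whenever the coordinates of $W$ in $\calW$ are algebraically independent over $\BQ$. It is also hypertranscendental for Lebesgue-almost every self-adjoint $W\in\calW$, and for almost every $W\in\calW$ with positive coefficients. In the last case $F_W$ is the partition function of a spin system on random planar maps.

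\subsection{Natural boundaries and the radius of convergence}

The remaining results concern individual models. A \emph{quadratic family} is a family in two matrices $X,Y$ of the form
\begin{equation}\label{eq.quad}
W_t=u(t,X)-\frac12\sum_{i,j}Q_{ij}(t)\,X^iYX^jY,
\end{equation}
where the sum is finite, $u\in t\BQ[t,x]$ and $Q_{ij}=Q_{ji}\in t\BQ[t]$. The trace of $W_t$ is real when $t$ is real.

\begin{theorem}\label{thm.boundary}
The quadratic family given by \eqref{eq.explicit} below has the planar limit
\[
F(t)=\frac4{15}\sum_{k\ge0}6300^k\,t^{2\cdot7^k}.
\]
This function is hypertranscendental, and the unit circle is its natural boundary.
\end{theorem}

So 't Hooft's disc can be the entire domain of existence of the planar limit. The next theorem describes the possible sizes of this disc.

\begin{theorem}\label{thm.radius}
For a real number $\rho>0$ the following are equivalent.
\begin{itemize}
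\item[(a)] $\rho$ is the radius of convergence of the planar limit of a family with rational coefficients, in any number of matrices.
\item[(b)] $\rho=\liminf_j\rho_j$ for a computable sequence $(\rho_j)$ of rational numbers.
\item[(c)] Some quadratic family has a planar limit with radius of convergence $\rho$ and natural boundary $|t|=\rho$.
\end{itemize}
\end{theorem}

Condition (b) holds for every computable number. It also holds for many uncomputable ones, such as $\sum2^{-n}$, summed over the indices of the Turing machines that halt.

\begin{theorem}\label{thm.undecidable}
No algorithm separates the quadratic families whose planar limit is a polynomial from those whose planar limit has radius of convergence $1$ and a natural boundary on $|t|=1$.
\end{theorem}

In particular, one cannot decide whether a planar limit is algebraic, whether it is holonomic, or whether it can be continued to $t=2$.

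\begin{remark}
The series in Theorems \ref{thm.boundary}--\ref{thm.undecidable} also occur in the coupling grading, with four matrices and coefficients in $\BQ(i)$. Given $W_t=\sum_{k\ge1}t^kW_k(X_1,X_2)$, put $Z=X_3+iX_4$ and
\[
W=\tfrac12(X_3-iX_4)+\sum_kW_kZ^{k-1}.
\]
Neither $Z$ nor $X_3-iX_4$ contracts with itself. Integration over $X_3,X_4$ therefore replaces $Z$ by the scalar $t$, and $\calF_0(tW)=\calF_0(W_t)$.
\end{remark}

Our constants $d_0$ and $r_0$ are large, and the families in the last three theorems have coefficients of both signs. We leave the following questions open.

\begin{problem}
Does Theorem \ref{thm.generic}(a) hold with $d_0=4$? Does (b) hold with $r=2$? Can a potential with positive coefficients produce a natural boundary?
\end{problem}

\subsection{Methods and related work}

For Theorem \ref{thm.generic} it suffices to find one degeneration of the potential whose leading term is hypertranscendental. We weight polygons by their curvature, so that only cubic maps survive. Curvature weights were used by Kazakov, Staudacher and Wynter \cite{KSW} to select almost flat maps. To pass to two matrices we borrow the curvature count of small cancellation theory \cite[Ch.~V]{LS}.

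The other theorems start from an observation in \cite[\S4]{GP}. By Haagerup's formula, the planar limit is a quadratic form in Chebyshev coefficients as long as the support stays fixed. A similar mechanism is familiar for unitary matrix models \cite{AM}. We arrange a cancellation that fixes the support to all orders in $t$. We then use the second matrix to make the quadratic form simulate a counter machine, in the multiplicative encoding of Minsky \cite{Mi} and Conway \cite{Co}.

Simulation of computation has been used for related purposes elsewhere. Examples are non-holonomic return probabilities on groups \cite{GaP}, the entropies of shifts of finite type \cite{HM}, and the spectral gap problem \cite{CPW}. Theorem \ref{thm.radius} is an analogue of the characterization in \cite{HM}.

\subsection{The plan of the paper}

Section \ref{sec.da} contains two lemmas on differential equations. In Section \ref{sec.tiles} we construct a rigid family of cubic maps, and in Section \ref{sec.generic} we use it to prove Theorem \ref{thm.generic}. Sections \ref{sec.cheb} and \ref{sec.prog} compute the planar limits of certain quadratic families and give Theorem \ref{thm.boundary}. Theorems \ref{thm.radius} and \ref{thm.undecidable} are proved in Section \ref{sec.machines}.

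\section{Differentially algebraic series}\label{sec.da}

Put $\theta=t\,d/dt$. The two lemmas below are known; compare \cite{RG} and \cite{LR}. We include their short proofs.

\begin{lemma}\label{lem.Q}
A series $f\in\BC[[t]]$ is differentially algebraic if and only if $f,\theta f,\theta^2f,\dots$ are algebraically dependent over $\BQ$. In that case $t^ef$ is differentially algebraic for every integer $e\ge0$.
\end{lemma}

\begin{proof}
Take an equation for $f$ of minimal order $k$, and among those one of minimal degree. Its partial derivative in the last variable does not vanish at $f$. Differentiating the equation then shows that all derivatives of $f$ lie in the field generated by $t,f,\dots,f^{(k)}$ and the coefficients of the equation. This field has finite transcendence degree over $\BQ$, and it contains every $\theta^j(t^ef)$. So these series are dependent over $\BQ$.

Conversely, $\theta^jf$ equals $t^jf^{(j)}$ plus terms of lower order. A nonzero relation among the $\theta^jf$ is therefore a nonzero differential equation.
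\end{proof}

\begin{lemma}\label{lem.gap}
Let $A\ge1$, $B\ge0$ and $b\ge2$ be integers. A power series $f=\sum_kc_kt^{Ab^k-B}$ with infinitely many nonzero $c_k$ is hypertranscendental.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.Q} we may take $B=0$ and suppose that $P(f,\theta f,\dots)=0$, where $P\in\BQ[y_0,y_1,\dots]$ has degree $d\ge1$. In the part of $P$ of degree $d$, replace each monomial $y_{i_1}\cdots y_{i_d}$ by $\sum_{\sigma\in S_d}x_{\sigma(1)}^{i_1}\cdots x_{\sigma(d)}^{i_d}$. These symmetric polynomials are linearly independent, so the result $\tilde P$ is nonzero.

Let $k_1,\dots,k_d$ be distinct. The number $n=b^{k_1}+\dots+b^{k_d}$ has digit sum $d$ in base $b$. Carries lower the digit sum, so this is the only way to write $n$ as a sum of at most $d$ powers of $b$. Hence the coefficient of $t^{An}$ in $P(f,\theta f,\dots)$ is
\[
c_{k_1}\cdots c_{k_d}\,\tilde P(Ab^{k_1},\dots,Ab^{k_d}).
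\]
Thus $\tilde P$ vanishes on all tuples of distinct elements of an infinite set. This forces $\tilde P=0$, a contradiction.
\end{proof}

\section{A rigid family of cubic maps}\label{sec.tiles}

In this section and the next, the faces of a map are the polygons of \eqref{eq.wick}. We use Euler's formula for a connected planar map in the form
\begin{equation}\label{eq.euler}
\sum_{\text{faces }f}(6-\deg f)=12+2\sum_{\text{vertices }v}(\deg v-3).
\end{equation}

For $h\ge1$ we build a cubic map $M_h$ from $2h+2$ concentric circles, oriented counterclockwise. Starting from the center, they are one $S$-circle, $h$ $D$-circles, $h$ $H$-circles and one $N$-circle. The vertices have types, as follows.
\begin{itemize}
\item The $S$-circle has three vertices of type $S$. The $N$-circle has three vertices of type $N$.
\item On a $D$-circle the types $D_0,D_1,D_2$ repeat periodically. On an $H$-circle the types $H_0,H_1,H_2$ repeat periodically.
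\item The types $S,D_1,D_2,H_0$ are \emph{outward}, and the other types are \emph{inward}.
\end{itemize}
The outward vertices of each circle are joined bijectively to the inward vertices of the next circle by disjoint edges, called \emph{rungs}. A $D$-circle doubles the number of rungs and an $H$-circle halves it. The successive annuli therefore contain $3,6,\dots,3\cdot2^h,\dots,6,3$ rungs.

The faces of $M_h$ are two triangles, at the center and at infinity, and the \emph{cells} between consecutive rungs. Their number is
\begin{equation}\label{eq.nh}
n_h=9\cdot2^h-4,
\end{equation}
and their degrees lie between $3$ and $7$.

At a vertex of type $\tau$, label the half-edges $(\tau,0),(\tau,1),(\tau,2)$ in clockwise order, starting with the rung. Read each face counterclockwise. The \emph{color} of a side is the ordered pair of labels at its start and at its end. Exchanging the two labels defines an involution $\alpha\mapsto\bar\alpha$ on colors, without fixed points.

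A \emph{tile} is a cyclic word of colors that occurs as a face of some $M_h$. There are finitely many tiles. A \emph{tiling} is a sphere glued from copies of tiles, in which sides of color $\alpha$ are paired with sides of color $\bar\alpha$.

\begin{lemma}\label{lem.tiles}
\begin{itemize}
\item[(a)] In a tiling every vertex degree is a multiple of $3$. If $\alpha\beta$ is a subword of a tile, then $\bar\beta\bar\alpha$ is not a subword of any tile.
\item[(b)] A cubic tiling with $n$ faces exists if and only if $n=n_h$ for some $h\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) At each corner of a tile, a side ending with $(\tau,i)$ is followed by a side starting with $(\tau,i+1)$, where $i\in\BZ/3\BZ$. Both assertions follow.

(b) Each $M_h$ is a cubic tiling. Conversely, consider any cubic tiling. By the proof of (a), each vertex has a type and carries the same three labels as in $M_h$. Each edge carries a pair of labels that occurs in some $M_h$. Hence the edges other than rungs form disjoint oriented circles, each with one of the four periodic patterns. Outward rungs leave a circle on its right and inward rungs on its left.

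Take a circle that is not an $N$-circle. The faces on its right are cells, and consecutive cells share a rung. The far end of that rung is an inward vertex, where the far boundaries of the two cells join. These cells therefore fill an annulus, whose other boundary is the entire left side of a single circle. The same argument applies on the left of any circle that is not an $S$-circle. The only face that can lie on the left of an $S$-circle, or on the right of an $N$-circle, is a triangle.

The tiling is connected and is not a torus. So it is a chain of annuli between two triangles. The colors of the rungs allow only the successions $SD$, $DD$, $DH$, $HH$ and $HN$ of circles. The number of rungs starts and ends at $3$, so there are equally many $D$-circles and $H$-circles. The number of faces is then given by \eqref{eq.nh}.
\end{proof}

\section{The planar limit of a generic potential}\label{sec.generic}

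\subsection{Coding colors by words}

Put $Z=(X_1+iX_2)/\sqrt2$ and $\bar Z=(X_1-iX_2)/\sqrt2$. We use the alphabet $\{Z,\bar Z\}$ for two matrices and $\{Z,\bar Z,X_3\}$ for three, with the convention $\bar X_3=X_3$. For words in these letters, $\kappa_n$ counts the gluings that pair each letter $x$ with a letter $\bar x$.

Write $w^{\rev}$ for the reversal of $w$, and $w^*$ for the reversal with all letters conjugated. A word is \emph{reduced} if it has no subword $x\bar x$. An \emph{$\ell$-window} of a word is a subword of length $\ell$ at a specified position.

\begin{lemma}\label{lem.code}
For large $\ell$ and $L=100\ell$ there are words $\code(\alpha)$ of length $L$, in either alphabet, with the following properties.
\begin{itemize}
\item[(a)] $\code(\bar\alpha)=\code(\alpha)^*$ for every color $\alpha$.
\item[(b)] The $\ell$-windows of all the words $\code(\alpha)$ and $\code(\alpha)^{\rev}$ are pairwise different as words.
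\item[(c)] With three letters, $\code(\alpha_1)\cdots\code(\alpha_k)$ is cyclically reduced for every tile $\alpha_1\cdots\alpha_k$.
\end{itemize}
\end{lemma}

\begin{proof}
For one color in each pair $\{\alpha,\bar\alpha\}$, choose $\code(\alpha)$ independently and uniformly at random. Define the other words by (a). With three letters, put $(x_0,x_1,x_2)=(Z,\bar Z,X_3)$, and for $\alpha=((\tau,i),(\tau',j))$ choose only among reduced words that start with $x_i$ and end with $\bar x_j$. Each corner of a tile then reads $\bar x_jx_{j+1}$, which gives (c).

Consider two windows that differ in their word or in their position. If they use the same random letters in the same order, then they are letterwise conjugate. They are then unequal, since not all their letters are $X_3$.

In every other case, equality of the two windows determines at least $(\ell-1)/2$ of the random letters from earlier ones. When a word, or a reduced word, is generated letter by letter, each such condition has conditional probability at most $1/2$. Prescribing the end letters costs a bounded factor. So equality has probability $O(2^{-\ell/2})$. There are $O(\ell^2)$ pairs of windows, and (b) holds with positive probability.
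\end{proof}

To obtain symmetric potentials we add mirror images. Introduce a second copy $\alpha^\flat$ of each color, paired with $\bar\alpha^\flat$, and put $\code(\alpha^\flat)=\code(\alpha)^{\rev}$. For each tile $\alpha_1\cdots\alpha_k$ add the tile $\alpha_k^\flat\cdots\alpha_1^\flat$. A tiling uses only one of the two copies, so Lemma \ref{lem.tiles} remains true.

For a tile $T=\alpha_1\cdots\alpha_k$, put $|T|=k$ and $\code(T)=\code(\alpha_1)\cdots\code(\alpha_k)$. We call the factors $\code(\alpha_i)$ the \emph{blocks} of $\code(T)$.

\begin{lemma}\label{lem.arc}
Suppose that $w$ and $w^*$ are subwords of the cyclic words $\code(T)$ and $\code(T')$, and that $|w|\ge3\ell$. Then exactly one block of $\code(T)$ has at least $\ell$ letters in $w$. If its color is $\alpha$, it lies opposite a block of color $\bar\alpha$. In particular $|w|<L+2\ell$.
\end{lemma}

\begin{proof}
A stretch of $3\ell$ letters of $w$ contains at most one block boundary of $\code(T)$ and at most one of $\code(T')$. So it contains an $\ell$-window that lies within a single block on both sides. By Lemma \ref{lem.code}(a) and (b), these two blocks have paired colors and are exactly aligned.

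All blocks have length $L$, so the alignment persists along $w$. By Lemma \ref{lem.code}(b) again, every block with at least $\ell$ letters in $w$ lies opposite a block of the paired color. If there were two such blocks, there would be two consecutive ones. This contradicts Lemma \ref{lem.tiles}(a).
\end{proof}

\begin{proposition}\label{prop.curv}
Suppose that the polygons $\code(T_1),\dots,\code(T_n)$ can be glued into a sphere with no vertex of degree one. Then
\[
\sum_{i=1}^n(6-|T_i|)\ge12.
\]
If equality holds, then $T_1,\dots,T_n$ can be glued into a cubic tiling.
\end{proposition}

\begin{proof}
The map is not a cycle, since the two faces of a cycle would violate Lemma \ref{lem.arc}. Erase the vertices of degree two. This gives a map $M$ whose vertex degrees are all at least $3$.

The two sides of an edge of $M$ read $w$ and $w^*$ for some word $w$, so $|w|<L+2\ell$. The $i$th face has perimeter $|T_i|L$, where $|T_i|\le7$. Its degree in $M$ is therefore at least $|T_i|$. The inequality now follows from \eqref{eq.euler}.

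If equality holds, then $M$ is cubic and its $i$th face has degree $|T_i|$. Every edge of $M$ then has more than $L-12\ell$ letters. By Lemma \ref{lem.arc} it contains, on each of its sides, more than $L-14\ell>L/2$ letters of one block, and the two blocks have paired colors. So the sides of each face correspond bijectively to its blocks, in cyclic order. This exhibits $M$ as a tiling.
\end{proof}

With three letters there are no vertices of degree one, by Lemma \ref{lem.code}(c). With two letters we remove them by Wick ordering. For a cyclic word $w$ of length at least $3$, put
\[
{:}w{:}=\sum_I(-1)^{|I|}\,w_I.
\]
Here $I$ runs over the sets of disjoint pairs of cyclically adjacent conjugate letters of $w$, and $w_I$ is $w$ with these pairs deleted.

A vertex of degree one is the same thing as a pair of adjacent sides glued to each other. Gluings that involve $w_I$ correspond to gluings that involve $w$ and fold every pair in $I$ in this way. By inclusion and exclusion, $\kappa_n({:}w_1{:},\dots,{:}w_n{:})$ counts the gluings of $w_1,\dots,w_n$ with no vertex of degree one.

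\subsection{Proof of Theorem \ref{thm.generic}}

We first construct a curve $W(s)$ in $\calW$, defined for $s\ne0$, such that
\begin{equation}\label{eq.degen}
F_{W(s)}(t)\in s^{12}\big(g(t)+s\,\BC[s][[t]]\big)
\end{equation}
with $g$ hypertranscendental.

In case (a), use two letters and put
\[
W(s)=\sum_Ts^{6-|T|}\,{:}\code(T){:}.
\]
This potential is symmetric and has degree at most $d_0=7L$. Proposition \ref{prop.curv} gives \eqref{eq.degen} for some series $g$, whose coefficients are sums of nonnegative terms. By the same proposition and Lemma \ref{lem.tiles}(b), only gluings of $n_h$ polygons contribute to $g$. Every $h\ge1$ does contribute, as one sees by subdividing the edges of $M_h$. Hence
\[
g(t)=\sum_{h\ge1}c_h\,t^{n_h},\qquad c_h>0.
\]

In case (b), use three letters and put $W(s)=\sum_Ts^{6-|T|}\code(T)$. A cubic tiling with $n$ faces has $3(n-2)$ edges. The same argument applies, with the exponent $n_h$ replaced by $3L(n_h-2)$ in the edge grading and by $3L(n_h-2)-n_h$ in the face grading.

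In case (c), cut each tile into triangles along diagonals, and give each diagonal a new pair of colors. Represent each pair of colors by the letters $Z,\bar Z$ of its own pair of Hermitian matrices. This fixes $r_0$. Let $W(s)$ be the sum of all the triangles, where one triangle of each tile $T$ has coefficient $s^{6-|T|}$ and the others have coefficient $1$.

The triangles of a tile are arranged in a tree. So in any gluing the new colors force the triangles to reassemble into whole tiles. Lemma \ref{lem.tiles} and \eqref{eq.euler} now give \eqref{eq.degen}, with positive coefficients in $g$ exactly at the exponents $4n_h-12$.

In every case $g$ is hypertranscendental, by \eqref{eq.nh} and Lemma \ref{lem.gap}.

For a nonzero $P\in\BQ[y_0,y_1,\dots]$, put
\[
\calZ_P=\{W\in\calW: P(F_W,\theta F_W,\dots)=0\}.
\]
This is an algebraic set defined over $\BQ$. By Lemma \ref{lem.Q}, the set in the theorem is the union of the countably many $\calZ_P$.

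Suppose that $\calZ_P=\calW$. Let $P_0$ be the nonzero homogeneous part of $P$ of lowest degree. Substitute $W(s)$ and take the lowest power of $s$. By \eqref{eq.degen} we get $P_0(g,\theta g,\dots)=0$, which is impossible. So every $\calZ_P$ is a proper subset of $\calW$. \qed

\section{Chebyshev polynomials and quadratic families}\label{sec.cheb}

Let $C_n$ be the Chebyshev polynomial normalized by $C_n(z+z^{-1})=z^n+z^{-n}$. Let $\omega$ be the arcsine law on $[-2,2]$, so that $\int C_kC_n\,d\omega=2\delta_{kn}$ for $n\ge1$ and $k\ge0$. Haagerup's formula \cite[\S3.3]{GP} gives, for $x\in[-2,2]$ and $n\ge1$,
\begin{equation}\label{eq.haagerup}
\int\log|x-y|\,\omega(dy)=0,\qquad
\int\log|x-y|\,C_n(y)\,\omega(dy)=-\frac{C_n(x)}n.
\end{equation}

Let $a,b\ge1$ be integers and let $v\in t\BQ[t]$. With $\xi=C_a(x)$ and $\eta=C_b(y)$, put
\[
q_{a,b,v}(x,y)=1-v\xi\eta+v^2(\xi^2+\eta^2-2)-v^3\xi\eta+v^4.
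\]
If $x=z+z^{-1}$ and $y=\zeta+\zeta^{-1}$, this is the product of the four factors $1-vz^{\pm a}\zeta^{\pm b}$. Therefore
\begin{equation}\label{eq.logq}
-\log q_{a,b,v}(x,y)=\sum_{j\ge1}\frac{v^j}j\,C_{aj}(x)C_{bj}(y).
\end{equation}
Put $Q_{a,b,v}(x,y)=q_{a,b,v}(x,y)\,q_{a,b,v}(y,x)$.

Fix a finite list of triples $(a,b,v)$, with repetitions allowed. Fix also a polynomial $u=\sum_{n\ge1}u_nC_n$ with $u_n\in t\BQ[t]$. These data define a quadratic family \eqref{eq.quad} through
\begin{equation}\label{eq.Q}
Q(x,y)=\prod_{(a,b,v)}Q_{a,b,v}(x,y)=1+\sum_{i,j}Q_{ij}(t)\,x^iy^j.
\end{equation}

A sequence $m=(m_n)$ in $\BQ[[t]]$ is \emph{null} if the order of $m_n$ in $t$ tends to infinity. On null sequences define
\begin{equation}\label{eq.Phi}
\Phi(t,m)=\sum_nu_nm_n+\sum_{(a,b,v)}\sum_{j\ge1}\frac{v^j}j\,m_{aj}m_{bj}
-\frac{m_2}2-\sum_{n\ge1}\frac{m_n^2}{2n}.
\end{equation}

\begin{proposition}\label{prop.crit}
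Let $m$ be a null sequence at which all the derivatives $\partial\Phi/\partial m_n$ vanish. Suppose that
\begin{equation}\label{eq.edge}
1+\sum_nm_n=0,\qquad 1+\sum_n(-1)^nm_n=0.
\end{equation}
Then the planar limit of the family is $F(t)=\Phi(t,m)-\frac14$.
\end{proposition}

\begin{proof}
All identities below are understood coefficient by coefficient in $t$. Let $x_1,\dots,x_N$ be the eigenvalues of $X$. In an eigenbasis of $X$, the weight of $Y$ is $\exp(-\frac N2\sum_{k,l}Q(x_k,x_l)|Y_{kl}|^2)$. Integrating over $Y$ and writing $K=-\log Q$, we get
\begin{equation}\label{eq.Z}
\BE\exp(N\Tr W_t)=\BE\exp\Big(N\sum_ku(x_k)+\frac12\sum_{k,l}K(x_k,x_l)\Big).
\end{equation}

For a polynomial $f$, let $\mu(f)\in\BQ[[t]]$ be the large $N$ limit of the expectation of $N^{-1}\Tr f(X)$ in the model. By Wick's theorem, expectations of products of normalized traces factorize in this limit. Integration by parts in \eqref{eq.Z} therefore gives the loop equation
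\begin{equation}\label{eq.loop}
(\mu\otimes\mu)\Big(\frac{f(x)-f(y)}{x-y}\Big)=\mu(fU_\mu'),
\qquad U_\mu(x)=\frac{x^2}2-u(x)-\mu\big(K(x,\cdot)\big).
\end{equation}
Take $f=x^k$. Then \eqref{eq.loop} expresses each coefficient of $\mu(x^{k+1})$ through lower moments and lower orders in $t$. So it has only one solution with $\mu(1)=1$.

We claim that this solution is
\[
\nu=\Big(1+\frac12\sum_nm_nC_n\Big)\omega.
\]
We have $\nu(1)=1$ and $\nu(C_n)=m_n$. By \eqref{eq.logq}, the equations $\partial\Phi/\partial m_n=0$ say that $U_\nu$ equals $-\sum_nm_nC_n/n$ up to a constant. By \eqref{eq.haagerup}, this sum is $2\int\log|x-y|\,\nu(dy)$. Hence $U_\nu'=2H\nu$ on $(-2,2)$, where $H\nu(x)=\mathrm{p.v.}\int(x-y)^{-1}\nu(dy)$.

Condition \eqref{eq.edge} says that $1+\frac12\sum m_nC_n$ vanishes at $\pm2$. So each coefficient of $\nu$ has as its density a polynomial times $\sqrt{4-x^2}$, and this density lies in $L^2$. The antisymmetry of the Hilbert transform on $L^2$ gives
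\[
(\nu\otimes\nu)\Big(\frac{f(x)-f(y)}{x-y}\Big)=2\nu(fH\nu)=\nu(fU_\nu').
\]
Thus $\mu=\nu$.

Finally, differentiate the logarithm of \eqref{eq.Z} in $t$ and let $N\to\infty$. This gives $F'(t)=(\partial_t\Phi)(t,m)$. Since $m$ is a critical point, the right side is the total derivative of $\Phi(t,m(t))$. At $t=0$ the critical point has $m_2=-1$ and no other nonzero term, so $\Phi=\frac14$ there. As $F(0)=0$, the result follows.
\end{proof}

\section{Programming the planar limit}\label{sec.prog}

\subsection{An exact formula}

Let $\calS$ be the set of positive integers coprime to $30$. An \emph{instruction} is a quadruple $(a,b,c,v)$ with $a,b\in\calS$, $c\in30a\BZ$ and $v\in t\BQ[t]$. For each $j\in\calS$ it allows a step from $aj$ to $bj$, with weight $cv^j$. A \emph{program} consists of finitely many instructions and a starting point $n_0\in\calS$.

For $n\in\calS$, let $G(n)$ be the sum over all paths from $n_0$ to $n$ of the product of the weights of the steps. The empty path has weight $1$. Every step raises the order in $t$, so $(G(n))$ is a well-defined null sequence.

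\begin{theorem}\label{thm.prog}
From a program one can effectively construct a quadratic family whose planar limit is
\[
F(t)=\frac4{15}\,t^2\sum_{n\in\calS}n\,G(n)^2.
\]
\end{theorem}

\begin{proof}
On null sequences $y=(y_n)_{n\in\calS}$ define
\[
(\calB y)_n=\sum_{(a,b,c,v):\ a\mid n}c\,v^{n/a}\,y_{bn/a},
\qquad
\Psi(y)=t\,y_{n_0}-\sum_{n\in\calS}\frac{\big(y_n-(\calB y)_n\big)^2}{2n}.
\]
The operator $\calB$ raises the order in $t$, so $1-\calB$ is invertible. In the variables $z=(1-\calB)y$ we have $y_{n_0}=\sum_nG(n)z_n$. Hence $\Psi$ has a critical point $y^\circ$, given by $z_n=tnG(n)$, and
\begin{equation}\label{eq.value}
\Psi(y^\circ)=\frac{t^2}2\sum_nnG(n)^2.
\end{equation}

Expanding the square, we can write
\begin{equation}\label{eq.expand}
\Psi(y)=t\,y_{n_0}-\sum_{n\in\calS}\frac{y_n^2}{2n}
+\sum_{(A,B,\gamma,V)}\gamma\sum_{j\in\calS}\frac{V^j}j\,y_{Aj}\,y_{Bj}.
\end{equation}
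The finitely many quadruples $(A,B,\gamma,V)$ arise as follows. Each instruction contributes $(a,b,c/a,v)$. Each ordered pair of instructions, equal or not, contributes
\[
\Big(\frac{bg}a,\ \frac{b'g}{a'},\ -\frac{cc'}{2g},\ v^{g/a}\,v'^{\,g/a'}\Big),
\qquad g=\operatorname{lcm}(a,a').
\]
In all cases $A,B\in\calS$ and $\gamma\in15\BZ$.

We now run two copies of the program, with opposite signs, on the indices in $3\calS$ and in $5\calS$. Put
\[
u=t\Big(\frac{C_{3n_0}}3-\frac{C_{5n_0}}5\Big).
\]
For each quadruple in \eqref{eq.expand} and each $p\in\{3,5\}$, put $|\gamma|/p$ copies of the triple $(pA,pB,\operatorname{sgn}(\gamma)V)$ in the list \eqref{eq.Q}.

Consider a term $m_{pAj}m_{pBj}$ of \eqref{eq.Phi}. Neither index equals $2$. If $j\notin\calS$, neither index lies in $3\calS\cup5\calS$. If $j\in\calS$, both indices lie in $p\calS$; moreover $j$ is odd, so $(\operatorname{sgn}(\gamma)V)^j=\operatorname{sgn}(\gamma)V^j$. It follows that
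\[
\Phi(t,m)=\frac13\Psi\big((m_{3n})_{n\in\calS}\big)+\frac15\Psi\big((-m_{5n})_{n\in\calS}\big)
-\frac{m_2}2-\frac{m_2^2}4+R,
\]
where $R$ is a homogeneous quadratic form in the remaining variables.

A critical point of $\Phi$ is therefore given by
\[
m_2=-1,\qquad m_{3n}=y_n^\circ,\qquad m_{5n}=-y_n^\circ\qquad(n\in\calS),
\]
with all other terms zero. The indices $3n$ and $5n$ are odd and their terms cancel, so \eqref{eq.edge} holds. Proposition \ref{prop.crit} gives $F=(\frac13+\frac15)\Psi(y^\circ)$, and \eqref{eq.value} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm.boundary}}

Take $n_0=1$ and the single instruction $(1,7,30,t^6)$. The construction gives the family defined by \eqref{eq.quad} and \eqref{eq.Q} with
\begin{equation}\label{eq.explicit}
u=t\Big(\frac{C_3}3-\frac{C_5}5\Big),\qquad
Q=Q_{3,21,t^6}^{10}\;Q_{5,35,t^6}^{6}\;Q_{21,21,-t^{12}}^{150}\;Q_{35,35,-t^{12}}^{90}.
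\end{equation}
The only paths are $1\to7\to\dots\to7^k$, and $G(7^k)=30^kt^{7^k-1}$. Theorem \ref{thm.prog} gives the stated series, whose radius of convergence is $1$. It is hypertranscendental by Lemma \ref{lem.gap}.

Fabry's gap theorem \cite[Ch.~11]{Re} states that a series $\sum c_kt^{e_k}$ with increasing exponents and $e_k/k\to\infty$ has its circle of convergence as a natural boundary. It applies here. \qed

\section{The radius of convergence of the planar limit}\label{sec.machines}

\subsection{Counter machines}

A \emph{machine} has finitely many states and one register $m\in\calS$. It starts in a given state with $m=1$. Each state either halts or carries data $(a,b,b',s',s'',\lambda)$, where $a,b,b'\in\calS$, where $s',s''$ are states, and where $\lambda>0$ is rational. If $a$ divides $m$, the machine moves to $(s',mb/a)$. Otherwise it moves to $(s'',mb')$.

The exponent of a prime in $m$ is a counter, which can be increased, decreased and tested for zero. So these machines include the counter machines of \cite{Mi}.

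Let $(s_k,m_k)_{k\ge0}$ be the run of the machine. We call $m_k$ the \emph{cost} of step $k$, and we put
\[
M_k=\sum_{i<k}m_i,\qquad \Lambda_k=\prod_{i<k}\lambda_{s_i}^{m_i}.
\]

\begin{proposition}\label{prop.machine}
From a machine one can effectively construct a quadratic family with the following properties. If the machine halts, then $F$ is a polynomial. If it runs forever and $m_k\to\infty$, then the radius of convergence $\rho$ of $F$ satisfies
\begin{equation}\label{eq.rho}
-\log\rho=\limsup_k\frac{\log\Lambda_k}{M_k},
\end{equation}
and $|t|=\rho$ is a natural boundary.
\end{proposition}

\begin{proof}
Assign distinct primes $p_s\ge7$ to the states, dividing none of the numbers $a,b,b'$. Encode $(s,m)$ by $p_sm$, and put $n_0=p_{s_0}$. Let $c$ be $30$ times the product of all the $p_s$ and all the $a$. For each non-halting state $s$, put $v=\lambda t$ and take the three instructions
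\[
(p_sa,\ p_{s'}b,\ c,\ v^a),\qquad
(p_s,\ p_{s''}b',\ c,\ v),\qquad
(p_sa,\ p_{s''}ab',\ -c,\ v^a).
\]
At the point $p_sm$, only the second instruction applies if $a\nmid m$. If $a\mid m$, all three apply and the last two cancel. In both cases what remains is the step of the machine, with weight $c(\lambda t)^m$.

Under either hypothesis no configuration of the run repeats. Theorem \ref{thm.prog} gives
\[
F(t)=\frac4{15}\sum_kp_{s_k}m_k\,c^{2k}\Lambda_k^2\;t^{2+2M_k}.
\]
The sum is finite if the machine halts. If $m_k\to\infty$, then $k/M_k\to0$. Also $m_k=O(M_k)$. So \eqref{eq.rho} is the Cauchy--Hadamard formula, and Fabry's theorem gives the natural boundary.
\end{proof}

\subsection{Proof of Theorem \ref{thm.undecidable}}

Given a counter machine, add a new counter that increases at every step, and set every $\lambda$ equal to $1$. If the machine halts, the planar limit from Proposition \ref{prop.machine} is a polynomial. If it does not halt, then $m_k\to\infty$, so the planar limit has radius $1$ and a natural boundary. An algorithm that separates the two cases would solve the halting problem. \qed

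\subsection{Proof of Theorem \ref{thm.radius}}

Clearly (c) implies (a). Assume (a). By \eqref{eq.wick}, the coefficients $f_n$ of $F$ form a computable sequence of rationals. Let $\rho_n$ be a rational approximation of $\min(n,|f_n|^{-1/n})$, computed to within $1/n$. Then $\rho=\liminf\rho_n$, which is (b).

Now assume (b). By truncating the sequence we may suppose that $\lambda_-<1/\rho_j<\lambda_+$ for all $j$, where $\lambda_\pm$ are positive rationals. We will build a machine whose cost, at its $j$th stage, is concentrated in two peaks. The first peak carries the weight $\lambda_-$ and the second carries $\lambda_+$. The ratio of their heights will determine the average in \eqref{eq.rho}.

\smallskip\noindent\emph{The machine.}
A fixed number of counters suffices to compute every computable function \cite{Mi}. So we can fix a set of counters, including three named $\mathsf J,\mathsf A,\mathsf B$, with the following property. For every computable sequence of pairs of natural numbers $(\alpha_j,\beta_j)$ there is a subroutine that starts with $\mathsf J=j$ and ends with $(\mathsf J,\mathsf A,\mathsf B)=(j+1,\alpha_j,\beta_j)$. Its remaining counters start and end at zero, and each step changes each counter by at most one.

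Add three counters $\mathsf A',\mathsf E,\mathsf P$. Assign distinct primes $\pi_{\mathsf C}\ge7$ to all counters $\mathsf C$. Choose them so that $\pi_{\mathsf A'}>\pi_{\mathsf A}$ and $\pi_{\mathsf P}>\Pi^4$, where $\Pi$ is the product of the primes other than $\pi_{\mathsf P}$. These choices do not depend on the subroutine.

Stage $j=0,1,2,\dots$ consists of six phases.
\begin{enumerate}
\item Run the subroutine, adding one to $\mathsf E$ at each step.
\item While $\mathsf E>0$, move one unit from $\mathsf E$ to $\mathsf P$.
\item While $\mathsf B>0$, remove one unit from $\mathsf B$.
\item While $\mathsf A>0$, move one unit from $\mathsf A$ to $\mathsf A'$.
\item While $\mathsf A'>0$, remove one unit from $\mathsf A'$.
\item While $\mathsf P>0$, remove one unit from $\mathsf P$ and add two units to $\mathsf E$.
\end{enumerate}
Each of the phases (2)--(6) is a single state. We take $\lambda=\lambda_+$ in phases (4) and (5), and $\lambda=\lambda_-$ elsewhere. We will choose $\alpha_j,\beta_j\ge j$.

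\smallskip\noindent\emph{The costs.}
Let $e_j$ be the value of $\mathsf E$ after phase (1) of stage $j$. Then $e_{j+1}>2e_j$. From that moment on $\mathsf E+\mathsf P\ge e_j$, so $m_k\to\infty$.

Up to that moment the machine has made $O(e_j)$ steps. During them $\mathsf P\le e_j/2$, and every other counter is at most $e_j$. Their total cost is therefore $O(e_j\pi_{\mathsf P}^{3e_j/4})$.

Let $H_j$ and $H_j'$ be the values of the register after phases (2) and (4) of stage $j$. Then $H_j\ge\pi_{\mathsf P}^{e_j}$, so the whole cost before phase (2) is $o(H_j)$. Moreover
\begin{equation}\label{eq.ratio}
H_j'/H_j=(\pi_{\mathsf A'}/\pi_{\mathsf A})^{\alpha_j}\,\pi_{\mathsf B}^{-\beta_j}.
\end{equation}
Within each of the phases (2)--(5) the costs form a geometric progression. Phases (2) and (3) together cost $(\sigma+o(1))H_j$, and phases (4) and (5) together cost $(\sigma'+o(1))H_j'$, where
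\[
\sigma=\frac{\pi_{\mathsf P}}{\pi_{\mathsf P}-\pi_{\mathsf E}}+\frac{\pi_{\mathsf B}}{\pi_{\mathsf B}-1},
\qquad
\sigma'=\frac{\pi_{\mathsf A'}}{\pi_{\mathsf A'}-\pi_{\mathsf A}}+\frac{\pi_{\mathsf A'}}{\pi_{\mathsf A'}-1}.
\]
Hence at the end of phase (5) the average $M_k^{-1}\log\Lambda_k$ equals $x_j+o(1)$, with
\[
x_j=\frac{\sigma H_j\log\lambda_-+\sigma'H_j'\log\lambda_+}{\sigma H_j+\sigma'H_j'}.
\]
This average is nondecreasing during phases (4) and (5), and nonincreasing at all other times. Its upper limit is therefore $\limsup_jx_j$.

\smallskip\noindent\emph{The choice of the subroutine.}
The numbers $\log(\pi_{\mathsf A'}/\pi_{\mathsf A})$ and $\log\pi_{\mathsf B}$ are positive and have an irrational ratio. So the values of \eqref{eq.ratio} with $\alpha_j,\beta_j\ge j$ are dense in $(0,\infty)$. The corresponding values of $x_j$ are dense in $(\log\lambda_-,\log\lambda_+)$.

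Hence there are $\alpha_j,\beta_j\ge j$ with $|x_j+\log\rho_j|<1/(j+1)$. This is a strict inequality between computable reals, so a search finds such a pair as a computable function of $j$. With this subroutine, $\limsup_jx_j=-\log\rho$. Proposition \ref{prop.machine} now gives (c). \qed

\begin{thebibliography}{BIPZ}

\bibitem[AM]{AM} O. Aharony, J. Marsano, S. Minwalla, K. Papadodimas and M. Van Raamsdonk, \emph{The Hagedorn/deconfinement phase transition in weakly coupled large $N$ gauge theories}, Adv. Theor. Math. Phys. \textbf{8} (2004), 603--696.

\bibitem[BBM]{BBM} O. Bernardi and M. Bousquet-M\'elou, \emph{Counting coloured planar maps: differential equations}, Comm. Math. Phys. \textbf{354} (2017), 31--84.

\bibitem[BE]{BE} M. Bousquet-M\'elou and A. Elvey Price, \emph{The generating function of planar Eulerian orientations}, J. Combin. Theory Ser. A \textbf{172} (2020), 105183.

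\bibitem[BS]{BS} M. Bousquet-M\'elou and G. Schaeffer, \emph{The degree distribution in bipartite planar maps: applications to the Ising model}, arXiv:math/0211070.

\bibitem[BIPZ]{BIPZ} E. Br\'ezin, C. Itzykson, G. Parisi and J.-B. Zuber, \emph{Planar diagrams}, Comm. Math. Phys. \textbf{59} (1978), 35--51.

\bibitem[Co]{Co} J. H. Conway, \emph{FRACTRAN: a simple universal programming language for arithmetic}, in Open Problems in Communication and Computation, Springer, 1987, 4--26.

\bibitem[CPW]{CPW} T. Cubitt, D. P\'erez-Garc\'ia and M. Wolf, \emph{Undecidability of the spectral gap}, Nature \textbf{528} (2015), 207--211.

\bibitem[GP]{GP} S. Garoufalidis and I. Popescu, \emph{Analyticity of the planar limit of a matrix model}, Ann. Henri Poincar\'e \textbf{14} (2013), 499--565.

\bibitem[GaP]{GaP} S. Garrabrant and I. Pak, \emph{Words in linear groups, random walks, automata and P-recursiveness}, J. Comb. Algebra \textbf{1} (2017), 127--144.

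\bibitem[GM]{GM} A. Guionnet and \'E. Maurel-Segala, \emph{Combinatorial aspects of matrix models}, ALEA \textbf{1} (2006), 241--279.

\bibitem[HM]{HM} M. Hochman and T. Meyerovitch, \emph{A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. \textbf{171} (2010), 2011--2038.

\bibitem[tH]{tH} G. 't Hooft, \emph{On the convergence of planar diagram expansions}, Comm. Math. Phys. \textbf{86} (1982), 449--464.

\bibitem[Ka]{Ka} V. Kazakov, \emph{Ising model on a dynamical planar random lattice: exact solution}, Phys. Lett. A \textbf{119} (1986), 140--144.

\bibitem[KSW]{KSW} V. Kazakov, M. Staudacher and T. Wynter, \emph{Almost flat planar diagrams}, Comm. Math. Phys. \textbf{179} (1996), 235--256.

\bibitem[KZ]{KZ} V. Kazakov and Z. Zheng, \emph{Analytic and numerical bootstrap for one-matrix model and ``unsolvable'' two-matrix model}, JHEP \textbf{06} (2022), 030.

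\bibitem[KP]{KP} M. Khalkhali, N. Pagliaroli et al., \emph{Bootstrapping the critical behavior of multi-matrix models}, JHEP \textbf{02} (2025), 158.

\bibitem[KNN]{KNN} J. Koplik, A. Neveu and S. Nussinov, \emph{Some aspects of the planar perturbation series}, Nuclear Phys. B \textbf{123} (1977), 109--131.

\bibitem[Ko]{Ko} I. Kostov, \emph{Exact solution of the six-vertex model on a random lattice}, Nuclear Phys. B \textbf{575} (2000), 513--534.

\bibitem[Li]{Li} H. W. Lin, \emph{Bootstraps to strings: solving random matrix models with positivity}, JHEP \textbf{06} (2020), 090.

\bibitem[LR]{LR} L. Lipshitz and L. A. Rubel, \emph{A gap theorem for power series solutions of algebraic differential equations}, Amer. J. Math. \textbf{108} (1986), 1193--1213.

\bibitem[LS]{LS} R. Lyndon and P. Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

\bibitem[Mi]{Mi} M. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

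\bibitem[Re]{Re} R. Remmert, \emph{Classical Topics in Complex Function Theory}, Springer, 1998.

\bibitem[RG]{RG} J. F. Ritt and E. Gourin, \emph{An assemblage-theoretic proof of the existence of transcendentally transcendental functions}, Bull. Amer. Math. Soc. \textbf{33} (1927), 182--184.

\end{thebibliography}

\end{document}
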